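\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Q}{\mathbb{Q}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\sn}{sn}

\begin{document}
\title[Rigidity of properly embedded surfaces]{Rigidity of properly embedded surfaces of constant mean curvature in $\R^3,$ $SL_2(\C)/SU(2)$ and $\Sp^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a connected properly embedded surface is determined up to congruence, among all immersions, by its metric and its mean curvature $H,$ provided that $\inf H>0$ in $\R^3,$ $H\geq 1$ in $\HH^3,$ or $H\geq 0$ in $\Sp^3.$ The three bounds are sharp, and nothing is assumed on the topology, the Gauss curvature or the area growth. This proves the rigidity and isometry conjectures of Meeks for all properly embedded surfaces with non-zero constant mean curvature in $\R^3,$ and their analogues for Bryant surfaces in $\HH^3$ and for minimal surfaces in $\Sp^3.$ We also obtain a version in arbitrary dimension and co-dimension.
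\end{abstract}

\maketitle

\section{Introduction}
By the fundamental theorem of submanifold theory, a surface in a 3-dimensional space form is determined by its two fundamental forms. The Weierstrass-type representations involve less data. In the spinorial representations of Friedrich in $\R^3$ \cite{Fr} and of Morel in $\Sp^3$ and $\HH^3$ \cite{Mo}, the surface comes from a solution of a Dirac equation in which only the metric and the mean curvature $H$ appear. Bayard \cite{Ba} derived Morel's representation, the Bryant representation of the surfaces with $H=1$ in $\HH^3=SL_2(\C)/SU(2)$ \cite{Br} and the fundamental theorem from a single spinorial formula. These results leave open the question, going back to Bonnet, of whether the metric and $H$ determine the surface. Locally they do not: a simply connected non-umbilical CMC-surface belongs to a circle of isometric surfaces with the same $H$ \cite{La}. Globally one has to decide which solutions close up. For compact immersed surfaces uniqueness may still fail, as the tori of Bobenko, Hoffmann and Sageman-Furnas show \cite{BHS}.

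Meeks conjectured that, apart from the helicoid, a complete \emph{embedded} surface with constant mean curvature in $\R^3$ is \emph{rigid}: up to congruence, it has no other isometric immersion with the same mean curvature. He also conjectured that all its intrinsic isometries extend to $\R^3$ (see the introduction of \cite{MT1}). For $H=0,$ rigidity was proved for properly embedded surfaces with more than one end by Choi, Meeks and White \cite{CMW}, and for surfaces of finite genus by Meeks and Tinaglia \cite{MT1}. For $H\neq 0,$ Meeks and Tinaglia \cite{MT1} proved it under two simultaneous assumptions: the Gauss curvature is bounded, and the area or the genus in the ball of radius $R$ is $o(R^2)$ along a sequence $R\to\infty.$ Smyth and Tinaglia \cite{ST} showed that the isometric immersions with a given constant mean curvature form a finite set or a circle. In $\Sp^3,$ Ramanathan \cite{Ra} showed that a compact surface has only finitely many isometric minimal immersions up to congruence. For variable $H,$ Ros \cite{Ro} proved with Reilly's formula that a \emph{compact} embedded Euclidean hypersurface with $H\geq 0$ is rigid. Related results for compact hypersurfaces are in \cite{HM,LMW,Gu}.

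The aim of this paper is to prove both conjectures for every properly embedded surface of $\R^3$ with constant $H\neq 0.$ We prove the same for every properly embedded CMC-surface of $\HH^3$ with $|H|\geq 1,$ in particular for Bryant surfaces, and for every closed embedded CMC-surface of $\Sp^3,$ in particular for minimal ones. The genus, the number of ends and the Gauss curvature are arbitrary. In fact $H$ need not be constant: a lower bound suffices, and we find the optimal one in each space (Theorem \ref{thm1}). The method also extends the theorem of Ros to non-compact hypersurfaces, with a second immersion of any co-dimension (Theorem \ref{thm2}). We do not settle the conjectures for one-ended minimal surfaces of infinite genus in $\R^3,$ nor for complete surfaces which are not proper.

The proof does not compute periods. We show by a maximum principle on $M\times M$ that a second immersion cannot lengthen any chord lying on the mean convex side of the surface $M,$ and the very short chords then give back the second fundamental form. The comparison of chords is modelled on the classical lemmas of Cauchy and Schur. Maximum principles for two-point functions were developed by Huisken, Andrews and Brendle, among others; see \cite{An,Bre}. We also recall that J. Bernstein applied such a principle to pairs of isometric minimal immersions (we quote this from memory, and use no result of that work). The ingredients specific to our argument are a choice of frames at the two ends of a chord, a bounded barrier which localizes the problem without curvature estimates, and, for Bryant surfaces, the joint use of two choices of frames with opposite orientations.

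The plan is the following. Section \ref{sec prelim} collects preliminaries on chords. The main results are stated in Section \ref{sec main}, and deduced from the comparison of chords in Section \ref{sec proof}. The comparison is proved in the Euclidean and hyperbolic spaces in Section \ref{sec comparison}, in the limit case $\inf H=1$ of $\HH^3$ in Section \ref{sec bryant}, and in the sphere in Section \ref{sec sphere}. Section \ref{sec sharp} shows that the bounds on $H$ are sharp. An appendix contains some elementary computations.

\section{Preliminaries on the chords of a hypersurface}\label{sec prelim}
\subsection{Notation}
Let $\Q^m$ be the simply connected space form of dimension $m$ and curvature $\kappa\in\{0,-1,1\}.$ Throughout, $M\subset\Q^{n+1},$ $n\geq 2,$ is a smooth connected properly embedded hypersurface without boundary. We denote by $\Omega$ one of the two components of its complement and by $\nu$ the unit normal pointing into $\Omega.$ The scalar second fundamental form $II$ and the mean curvature $H=\frac1n\operatorname{tr}II$ refer to $\nu,$ so that $H=1$ if $\Omega$ is the Euclidean unit ball.

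We consider an isometric immersion $F:M\rightarrow\Q^N,$ $N\geq n+1,$ with vector-valued second fundamental form $II'$ and mean curvature vector $\vec H'=\frac1n\operatorname{tr}II'.$ We regard $\Q^{n+1}$ as totally geodesic in $\Q^N,$ and say that $F$ is \emph{trivial} if it is the restriction of an isometry of $\Q^N.$ On $M\times M$ we set
$$d(p,q)=\dist(p,q),\qquad d'(p,q)=\dist(F(p),F(q)),$$
where $\dist$ is the ambient distance. Both are at most the intrinsic distance $\dist_M.$ Since $M$ is properly embedded,
\begin{equation}\label{diag}
\dist_M(p,q)/d(p,q)\rightarrow 1\quad\mbox{as } d(p,q)\rightarrow 0,\mbox{ uniformly for $p$ in a compact set.}
\end{equation}

A \emph{chord} is a pair $(p,q)$ of distinct points of $M,$ not antipodal if $\kappa=1,$ such that the geodesic segment $[p,q]$ lies in $\overline\Omega.$ It is \emph{regular} if $[p,q]$ meets $M$ only at $p$ and $q,$ and transversally. The regular chords form an open subset of $M\times M.$

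Let $v$ be the unit tangent field of $[p,q],$ directed from $p$ to $q.$ For $X\in T_pM$ and $Y\in T_qM$ we write
$$X=a(X)v+X^\perp,\qquad Y=b(Y)v+Y^\perp,$$
and we regard $X^\perp$ and $Y^\perp$ as vectors of the same space $v^\perp$ by parallel transport. For a regular chord,
$$c_p:=\langle\nu_p,v\rangle=\sqrt{1-|a|^2}>0,\qquad c_q:=-\langle\nu_q,v\rangle=\sqrt{1-|b|^2}>0.$$
If $d'>0,$ we define $v',a',b',X'^\perp,Y'^\perp$ in the same way, from a minimizing segment joining $F(p)$ to $F(q)$ and the vectors $X'=F_*X,$ $Y'=F_*Y.$ Thus $a'$ and $b'$ are linear forms on $T_pM$ and $T_qM.$ We set
$$s_p=|a'|,\qquad s_q=|b'|,\qquad S=s_p^2+s_q^2\leq 2.$$

\subsection{Variations of the length}
We write $\Hess d\,(X,Y)$ for the Hessian of $d$ on $M\times M,$ evaluated as a quadratic form at $(X,Y)\in T_pM\oplus T_qM.$ Suppose that $\kappa\leq 0.$ We set $\sn t=t,$ $\tau(t)=0$ if $\kappa=0,$ and $\sn t=\sinh t,$ $\tau(t)=\tanh(t/2)$ if $\kappa=-1.$ The index form of the Jacobi field with end values $X^\perp,Y^\perp$ is
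$$I_d(X,Y)=\frac{|X^\perp-Y^\perp|^2}{\sn d}+\tau(d)\left(|X^\perp|^2+|Y^\perp|^2\right).$$
The variation formulas for the length give $\partial_{(X,Y)}d=b(Y)-a(X),$ $\partial_{(X,Y)}d'=b'(Y)-a'(X)$ and
\begin{equation}\label{hess}
\begin{aligned}
\Hess d\,(X,Y)&=I_d(X,Y)-c_pII(X,X)-c_qII(Y,Y),\\
\Hess d'(X,Y)&=I_{d'}(X',Y')-\langle II'(X,X),v'\rangle+\langle II'(Y,Y),v'\rangle.
\end{aligned}
\end{equation}
When these Hessians are summed over the vectors $(\alpha X_i,\beta Y_i),$ where $(X_i)$ and $(Y_i)$ are orthonormal bases, the second fundamental forms enter only through their traces. We remain free to choose the bases and the weights $\alpha,\beta.$

\subsection{Two lemmas on chords}
Here $\kappa$ is arbitrary.
\begin{lem}\label{lem adapted}
For a regular chord there exist orthonormal bases $(X_i)$ of $T_pM$ and $(Y_i)$ of $T_qM$ such that each $Y_i^\perp$ is a positive multiple of $X_i^\perp.$
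\end{lem}
\begin{proof}
By transversality, $X\mapsto X^\perp$ and $Y\mapsto Y^\perp$ are isomorphisms onto $v^\perp.$ Take the singular value decomposition of the resulting isomorphism $T_pM\rightarrow T_qM.$
\end{proof}
We call these bases \emph{adapted}. We denote by $x_i,y_i,x_i',y_i'$ the norms of $X_i^\perp,$ $Y_i^\perp,$ $X_i'^\perp,$ $Y_i'^\perp;$ for instance $x_i=\sqrt{1-a(X_i)^2}.$ For adapted bases,
\begin{equation}\label{adapted}
|X_i^\perp-Y_i^\perp|=|x_i-y_i|,\qquad |X_i'^\perp-Y_i'^\perp|\geq|x_i'-y_i'|.
\end{equation}

\begin{lem}\label{lem transverse}
Let $(p,q)$ be a chord such that $[p,q]$ meets $M$ only at its ends. Let $\phi:M\times M\rightarrow\R$ be $\theta$-Lipschitz in each variable for $\dist_M,$ with $\theta<1.$ If $\phi\leq d$ on all chords, with equality at $(p,q),$ then $(p,q)$ is regular.
\end{lem}
\begin{proof}
Suppose that $v$ is tangent to $M$ at $p$ (the case of $q$ is symmetric). Let $p_t$ be the geodesic of $M$ issuing from $p$ with velocity $v.$ For small $t>0$ the midpoint of $[p_t,q]$ lies in $\Omega.$ Let $P_t,Q_t$ be the ends of the component of $[p_t,q]\cap\Omega$ which contains it. Then $(P_t,Q_t)$ is a chord, and it tends to $(p,q)$ as $t\to0.$ Its length is $d(p,q)-\ell_t,$ where
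$$\ell_t=t+o(t)+\dist(p_t,P_t)+\dist(Q_t,q)>0.$$
By (\ref{diag}), $\dist_M(p,P_t)+\dist_M(q,Q_t)\leq(1+o(1))\ell_t.$ Hence $(\phi-d)(P_t,Q_t)\geq(1-\theta+o(1))\ell_t>0,$ a contradiction.
\end{proof}

\section{Statement of the main results}\label{sec main}
For a surface $M\subset\Q^3$ we consider the following three situations:
\begin{enumerate}
\item[(H1)] $\Q^3=\R^3$ and $\inf_MH>0;$
\item[(H2)] $\Q^3=\HH^3$ and $H\geq 1;$
\item[(H3)] $\Q^3=\Sp^3$ and $H\geq 0.$
\end{enumerate}

\begin{thm}\label{thm1}
Let $M\subset\Q^3$ be a connected properly embedded surface satisfying (H1), (H2) or (H3). Let $F:M\rightarrow\Q^3$ be an isometric immersion whose mean curvature $H',$ with respect to some unit normal field $\nu',$ satisfies $0\leq H'\leq H.$ Then $F$ is the restriction of an isometry of $\Q^3.$
\end{thm}

The immersion $F$ is not supposed to be injective or proper.

\begin{cor}\label{cor}
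Let $M$ be a connected properly embedded surface with constant mean curvature $H,$ either in $\R^3$ with $H\neq 0,$ or in $\HH^3$ with $|H|\geq 1,$ or in $\Sp^3.$ Then:
\begin{enumerate}
\item every isometric immersion of $M$ into the same space with mean curvature $\pm H$ is congruent to the inclusion;
\item every intrinsic isometry of $M$ extends to an ambient isometry.
\end{enumerate}
\end{cor}
Indeed, for (1) we choose $\Omega$ and $\nu'$ so that $H'=H\geq0,$ and (2) follows by applying (1) to the composition of the isometry with the inclusion.

\begin{thm}\label{thm2}
Let $M\subset\Q^{n+1},$ $n\geq2,$ be a connected properly embedded hypersurface, with $\inf H>0$ if $\kappa\in\{0,1\}$ and $\inf H>1$ if $\kappa=-1.$ Then every isometric immersion $F:M\rightarrow\Q^N$ with $|\vec H'|\leq H$ is trivial.
\end{thm}

Both theorems rest on the following comparison.

\begin{prop}\label{prop chords}
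Under the hypotheses of Theorem \ref{thm1} or of Theorem \ref{thm2}, every chord satisfies $d'\leq d.$
\end{prop}

\begin{rem}
Corollary \ref{cor} solves the period problem for the associate family. Suppose that $M$ is not umbilical, and let $F_\theta$ be the isometric immersion of its universal cover obtained by multiplying the Hopf differential by $e^{i\theta}$ \cite{La}. Then $F_\theta$ descends to $M$ only if $e^{i\theta}=1,$ or $e^{i\theta}=\pm1$ when $M$ is minimal in $\Sp^3.$ For a Bryant surface we have $F_\theta=g_\theta g_\theta^*,$ with $g_\theta$ a holomorphic null curve in $SL_2(\C).$ The statement is then that the deck transformations multiply $g_\theta$ on the right by elements of $SU(2)$ only when $e^{i\theta}=1.$
\end{rem}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec proof}
We admit Proposition \ref{prop chords} in this section. Let us first note that if $\gamma$ is a unit speed curve in $M$ with $II(\dot\gamma(0),\dot\gamma(0))>0,$ then $(\gamma(0),\gamma(t))$ is a chord for small $t>0.$ Indeed, the signed distance to $M,$ positive in $\Omega,$ has Hessian $-II$ on $TM.$ It is thus concave along $[\gamma(0),\gamma(t)],$ and it vanishes at both ends.

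\begin{lem}\label{lem II}
At each point of $M$ there is a unit vector $\xi$ normal to $F$ such that $II'=II\,\xi.$
\end{lem}
\begin{proof}
By the Gauss equations of the two immersions, the tensor
$$\Theta(X,Y,Z,W)=\langle II'(X,Y),II'(Z,W)\rangle-II(X,Y)II(Z,W)$$
is totally symmetric. Computing its double trace in two ways gives
\begin{equation}\label{norms}
|II'|^2-|II|^2=n^2(|\vec H'|^2-H^2)\leq 0.
\end{equation}
We may thus assume that $II\neq0.$ Let $(e_i)$ be an orthonormal basis of principal directions of $II,$ with curvatures $k_i>0$ for $i\leq m$ and $k_i\leq0$ for $i>m.$ Since $H\geq0,$ we have $m\geq1.$ We set
$$V=\operatorname{span}(e_1,\ldots,e_m),\qquad k=\sum_{i\leq m}k_i\geq nH,\qquad\eta=\sum_{i\leq m}II'(e_i,e_i).$$
Let $X\in V$ be a unit vector. Proposition \ref{prop chords} and Lemma \ref{lem curves}, applied to the geodesic of $M$ tangent to $X,$ give $|II'(X,X)|\geq II(X,X),$ that is $\Theta(X,X,X,X)\geq0.$ The mean of this quantity over the unit sphere of $V$ is a positive multiple of $\sum_{i,j\leq m}\Theta_{iijj}=|\eta|^2-k^2.$ Hence $|\eta|\geq k,$ and equality forces $\Theta$ to vanish on $V.$

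For $i\leq m<j$ we have $\Theta_{iijj}=\Theta_{ijij}=|II'(e_i,e_j)|^2.$ Summing $\Theta_{iijj}$ over $i\leq m$ and all $j,$ we get
$$|\eta|^2-k^2+\sum_{i\leq m<j}|II'(e_i,e_j)|^2=n\langle\eta,\vec H'\rangle-nHk\leq k(|\eta|-k).$$
It follows that $|\eta|=k$ and that $II'(e_i,e_j)=0$ for $i\leq m<j.$ So $\Theta$ vanishes on $V,$ and $\Theta(e_1,e_1,e_j,Z)=\Theta(e_1,e_j,e_1,Z)=0$ for $j>m$ and all $Z.$ Thus $\Theta(e_1,e_1,\cdot,\cdot)=0.$ This says that $\xi=II'(e_1,e_1)/k_1$ is a unit vector with $\langle II',\xi\rangle=II,$ and (\ref{norms}) gives the result.
\end{proof}

\noindent\textit{Proof of Theorem \ref{thm1}.} We identify $II'$ with $\langle II',\nu'\rangle.$ By the lemma, $II'=\pm II$ at each point, and so $H'=H.$ Then $II-II'$ is a traceless Codazzi tensor, i.e. the real part of a holomorphic quadratic differential. Either it vanishes identically, or its zeros are isolated and $II'=-II$ everywhere. In both cases $F$ is trivial by the fundamental theorem. \qed

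\medskip
\noindent\textit{Proof of Theorem \ref{thm2}.} Here $\xi=\vec H'/H$ is smooth. Let $X\in T_pM$ be a unit vector with $II(X,X)>0.$ Let $\gamma$ be the section of $M$ near $p$ by the totally geodesic surface tangent to $X$ and $\nu_p,$ parametrized by arc length with $\dot\gamma(0)=X.$ By the lemma, $\gamma$ and $F\circ\gamma$ have the same curvature function. By Proposition \ref{prop chords} and Lemma \ref{lem curves}, the torsion of $F\circ\gamma$ vanishes at $0.$ At that point the derivative of the curvature vector of $F\circ\gamma$ has the component $II(X,X)\nabla^\perp_X\xi$ orthogonal to $F_*T_pM$ and $\xi.$ Hence $\nabla_X^\perp\xi=0.$

These vectors $X$ span $T_pM,$ so $\xi$ is parallel. By the usual reduction of co-dimension, $F(M)$ lies in a totally geodesic $\Q^{n+1},$ in which its second fundamental form is $II.$ The fundamental theorem finishes the proof. \qed

\section{The comparison of chords in $\R^{n+1}$ and $\HH^{n+1}$}\label{sec comparison}
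In this section and the next, $\kappa\leq0$ and $H_0:=\inf H>0.$ We suppose by contradiction that some chord $(p_0,q_0)$ satisfies $d<d',$ and we fix $\lambda\in(0,1)$ such that $d<\lambda d'$ at $(p_0,q_0).$

\subsection{An extremal chord}
For $\delta>0$ we set
$$h(t)=\frac{1-e^{-\delta t}}{\delta},\qquad t\geq0.$$
This function is increasing and concave. It satisfies $h(t)\leq\min(t,1/\delta),$ $\dot h\leq 1,$ $\ddot h=-\delta\dot h$ and
\begin{equation}\label{add}
h(s+t)=h(t)+h(s)(1-\delta h(t)).
\end{equation}
We take $\delta$ so small that $d<\lambda h(d')$ at $(p_0,q_0).$

\begin{lem}\label{lem extremal}
For $0<\varepsilon<\delta(1-\lambda)$ there exist a regular chord $(p,q)$ and a smooth function $w:\Q^{n+1}\rightarrow[0,\lambda],$ with
\begin{equation}\label{cutoff}
|\nabla w|^2\leq\varepsilon^2w,\qquad|\Hess w|\leq\varepsilon,
\end{equation}
such that the function $Z(x,y)=w(x)h(d'(x,y))-d(x,y)$ on $M\times M$ vanishes at $(p,q)$ and has a local maximum there.
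\end{lem}
\begin{proof}
Let $\zeta:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty).$ For large $R,$ the function $w_0=\lambda\,\zeta(\dist(p_0,\cdot)/R)^2$ satisfies (\ref{cutoff}). Consider the chords $(x,y)$ on which $w_0(x)h(d')/d\geq1.$ For these, $x$ lies in a compact set, $d\leq1/\delta$ and $d\leq\lambda\dist_M.$ By properness and (\ref{diag}) they form a compact set, which contains $(p_0,q_0).$ So the quotient attains its maximum over all chords at some $(p,q),$ and this maximum is larger than $1.$ Dividing $w_0$ by it, we get a function $w$ which satisfies (\ref{cutoff}) and for which $Z\leq0$ on all chords, with equality at $(p,q).$

It remains to see that $(p,q)$ is regular. Suppose that an interior point $r$ of $[p,q]$ belongs to $M.$ Let $d_1,d_2$ be the lengths of the chords $(p,r),$ $(r,q),$ and let $h_1,h_2$ be the values of $h(d')$ on them. Since $Z\leq0$ and $|\nabla w|\leq\varepsilon,$
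\begin{equation}\label{sub}
d_1\geq w(p)h_1,\qquad d_2\geq(w(p)-\varepsilon d_1)h_2.
\end{equation}
The triangle inequality for $d'$ and (\ref{add}) give
$$d_1+d_2=w(p)h(d'(p,q))\leq w(p)h_2+d_1(1-\delta h_2),$$
that is $d_2\leq(w(p)-\delta d_1)h_2.$ Thus $h_2>0,$ and this contradicts (\ref{sub}) because $\varepsilon<\delta.$ Lemma \ref{lem transverse}, with $\theta=\lambda+\varepsilon/\delta,$ now applies.
\end{proof}

\subsection{The conditions at the maximum}
All quantities are now evaluated at the chord $(p,q)$ of Lemma \ref{lem extremal}. The symbol $o(1)$ denotes a quantity bounded in absolute value by a function of $n,H_0,\lambda,\delta,\varepsilon$ which tends to $0$ as $\varepsilon\to0,$ the other parameters being fixed. We will choose $\delta$ first and $\varepsilon$ afterwards.

Let $\mu=w(p)\dot h(d')\in(0,\lambda].$ Since $d=w(p)h(d')$ and $h$ is concave,
\begin{equation}\label{range}
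\mu d'\leq d\leq\lambda d',\qquad d\leq1/\delta.
\end{equation}
The differential of $Z$ vanishes, so $b=\mu b'$ and $a=\mu a'-h(d')\langle\nabla w,\cdot\rangle.$ By (\ref{cutoff}),
\begin{equation}\label{first}
b=\mu b',\qquad|a-\mu a'|^2\leq\varepsilon^2d/\delta.
\end{equation}
In particular $a=\mu a'+o(1).$ We introduce
$$u_p=\frac{\max(0,\langle\vec H'_p,v'\rangle)}{H(p)},\qquad u_q=\frac{\max(0,-\langle\vec H'_q,v'\rangle)}{H(q)}.$$
As $\vec H'$ is normal to $F$ and $|\vec H'|\leq H,$ we have $u_p^2+s_p^2\leq1$ and $u_q^2+s_q^2\leq 1.$ We also set
$$\Gamma_p=(1-\mu)\bigl(1+\mu(1-u_p)\bigr),$$
$$A_p=(n-\mu^2s_p^2)-\mu(n-s_p^2)=(1-\mu)(n+\mu s_p^2),$$
and define $\Gamma_q,A_q$ similarly. Since $n\geq2$ and $s_p^2\leq1-u_p^2,$
\begin{equation}\label{gain}
n\Gamma_p-A_p=\mu(1-\mu)\bigl(n(1-u_p)-s_p^2\bigr)\geq\mu(1-\mu)(1-u_p)^2,
\end{equation}
and the same holds at $q.$

\begin{lem}
For all orthonormal bases $(X_i)$ of $T_pM$ and $(Y_i)$ of $T_qM,$ and all $\alpha,\beta\in[0,1],$
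\begin{multline}\label{master}
\sum_i\Bigl(\mu I_{d'}(\alpha X_i',\beta Y_i')-I_d(\alpha X_i,\beta Y_i)\Bigr)+nH_0(\alpha^2\Gamma_p+\beta^2\Gamma_q)\\
\leq\delta\mu\sum_i\bigl(\beta b'(Y_i)-\alpha a'(X_i)\bigr)^2+o(1).
\end{multline}
\end{lem}
\begin{proof}
The Hessian of $Z$ is non-positive, and its value at $(X,Y)$ is
\begin{multline*}
\mu\Hess d'(X,Y)-\Hess d\,(X,Y)-\delta\mu\bigl(b'(Y)-a'(X)\bigr)^2\\
+2\dot h(d')\,\partial_Xw\,\bigl(b'(Y)-a'(X)\bigr)+h(d')\bigl(\langle\nabla_X\nabla w,X\rangle+\partial_\nu w\,II(X,X)\bigr).
\end{multline*}
We sum over the vectors $(\alpha X_i,\beta Y_i)$ and use (\ref{hess}). The second line contributes $o(1),$ apart from its term in $II.$ All the terms containing $II$ or $II'$ add up to at least
$$n\alpha^2H(p)\bigl(c_p-\mu u_p-\varepsilon/\delta\bigr)+n\beta^2H(q)\bigl(c_q-\mu u_q\bigr).$$
By (\ref{first}) and Lemma \ref{lem ineq} (ii), the two brackets are at least $\Gamma_p+o(1)$ and $\Gamma_q.$ Since $\Gamma_p,\Gamma_q\geq1-\lambda,$ they are positive for small $\varepsilon.$ We may therefore replace $H(p)$ and $H(q)$ by $H_0,$ which gives (\ref{master}).
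\end{proof}

We first use (\ref{master}) with adapted bases and $\alpha=\beta=1.$ Let $\bar x_i=\sqrt{1-\mu^2a'(X_i)^2}.$ Since $\bar x_i\geq\sqrt{1-\lambda^2},$ (\ref{first}) gives $(x_i-\bar x_i)^2=o(1)\,d.$ Lemma \ref{lem ineq} (i) gives $|\bar x_i-y_i|\leq\mu^2|x_i'-y_i'|.$ From the inequality $(s+t)^2\leq s^2/\lambda^2+t^2/(1-\lambda^2)$ and $\mu\leq\lambda$ we deduce
$$(x_i-y_i)^2\leq\mu^2(x_i'-y_i')^2+o(1)\,d.$$
We also have $\sum_ix_i'^2=n-s_p^2$ and $\sum_ix_i^2=n-\mu^2s_p^2+o(1),$ and likewise at $q.$ Using (\ref{adapted}), $d\leq\sn d$ and $\tau(d')\geq\tau(d),$ we obtain
\begin{multline}\label{main}
\left(\frac{\mu}{\sn d'}-\frac{\mu^2}{\sn d}\right)\sum_i(x_i'-y_i')^2-\tau(d)(A_p+A_q)+nH_0(\Gamma_p+\Gamma_q)\\
\leq2\delta\mu S+o(1).
\end{multline}

\subsection{The Euclidean case}
If $\kappa=0,$ the first term of (\ref{main}) is non-negative by (\ref{range}), and the second vanishes. Hence $2nH_0(1-\lambda)\leq4\delta+o(1),$ which is false if $\delta$ and then $\varepsilon$ are small. Proposition \ref{prop chords} is proved in $\R^{n+1}.$

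\subsection{The hyperbolic case}
Let $\kappa=-1.$ By $d\geq\mu d'$ and Lemma \ref{lem ineq} (iii), the coefficient of the sum in (\ref{main}) is at least $-\frac12\mu(1-\mu).$ By Lemma \ref{lem ineq} (iv), $\sum_i(1-x_i')\leq1-u_p$ and $\sum_i(1-y_i')\leq1-u_q,$ so that
$$\sum_i(x_i'-y_i')^2\leq\sum_i(1-x_i')^2+\sum_i(1-y_i')^2\leq(1-u_p)^2+(1-u_q)^2.$$
Moreover $1-\tau(d)\geq e^{-d},$ and (\ref{gain}) yields
\begin{align*}
nH_0\Gamma_p-\tau(d)A_p&=n(H_0-1)\Gamma_p+(1-\tau(d))A_p+(n\Gamma_p-A_p)\\
&\geq(1-\mu)\bigl(n(H_0-1)+ne^{-d}+\mu(1-u_p)^2\bigr).
\end{align*}
The same holds at $q,$ and (\ref{main}) becomes
\begin{equation}\label{hyp}
(1-\lambda)\Bigl(2n(H_0-1)+2ne^{-d}+\frac{\mu}{2}\bigl((1-u_p)^2+(1-u_q)^2\bigr)\Bigr)\leq2\delta\mu S+o(1).
\end{equation}
If $H_0>1,$ this is again false for small $\delta$ and $\varepsilon.$

\section{The limit case $\inf H=1$ in $\HH^3=SL_2(\C)/SU(2)$}\label{sec bryant}
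We now suppose that $n=2,$ $N=3,$ $H_0=1$ and $\vec H'=H'\nu'$ with $0\leq H'\leq H.$ This case contains the Bryant surfaces. Inequality (\ref{hyp}) no longer excludes long and almost normal chords, and we need two further choices in (\ref{master}).

We set $E=e^{-d}$ and denote by $C$ constants depending only on $\lambda.$ Since $E\geq e^{-1/\delta},$ we may take $\varepsilon$ so small that all the terms $o(1)$ below are at most $E^2$ in absolute value, and that the one in (\ref{hyp}) is at most $(1-\lambda)E.$

\subsection{The extremal chord is long and almost normal}
Let $U=(1-u_p)+(1-u_q),$ so that $S\leq2U.$ By (\ref{hyp}), $E+\mu U^2\leq C\delta\mu S.$ Hence
\begin{equation}\label{small}
U\leq C\delta,\qquad S\leq C\delta,\qquad E\leq C\delta.
\end{equation}
For small $\delta$ we thus have $u_p,u_q>0.$ Since $H'\geq0,$ this implies
\begin{equation}\label{signs}
c_p':=\langle\nu'_p,v'\rangle>0,\qquad c_q':=-\langle\nu'_q,v'\rangle>0.
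\end{equation}
Given orthonormal bases, we set $T=\sum_i\langle X_i^\perp,Y_i^\perp\rangle$ and $T'=\sum_i\langle X_i'^\perp,Y_i'^\perp\rangle.$ We expand (\ref{master}) by means of
$$I_d(X,Y)=\coth d\,\bigl(|X^\perp|^2+|Y^\perp|^2\bigr)-\frac{2\langle X^\perp,Y^\perp\rangle}{\sinh d}.$$
We have $\coth d'\geq1$ and $\coth d\leq1+CE^2.$ The coefficient of $\alpha^2$ on the left of (\ref{master}) is therefore at least $2\Gamma_p-A_p-CE^2,$ and similarly for $\beta^2.$ Using (\ref{gain}) and $1-u_p\geq s_p^2/2,$ $1-u_q\geq s_q^2/2,$ we get, whenever $\alpha^2+\beta^2=1,$
\begin{multline}\label{master2}
\frac{1-\lambda}{4}\,\mu\,(\alpha^2s_p^4+\beta^2s_q^4)+2\alpha\beta\left(\frac{T}{\sinh d}-\frac{\mu T'}{\sinh d'}\right)\\
\leq\delta\mu\sum_i\bigl(\beta b'(Y_i)-\alpha a'(X_i)\bigr)^2+CE^2.
\end{multline}

\subsection{Adapted bases with arbitrary weights}
For adapted bases, $T=\sum_ix_iy_i\geq2-C\delta$ by (\ref{first}) and (\ref{small}), while $T'\leq2.$ For small $\delta,$ the bracket multiplying $2\alpha\beta$ in (\ref{master2}) is then at least $(1-\lambda)/\sinh d\geq2(1-\lambda)E.$ By homogeneity, for all $\alpha,\beta\geq0,$
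$$4(1-\lambda)E\,\alpha\beta\leq(2\delta\mu s_p^2+CE^2)\alpha^2+(2\delta\mu s_q^2+CE^2)\beta^2.$$
Taking the discriminant and using (\ref{small}), we find
$$4(1-\lambda)^2E^2\leq(2\delta\mu s_p^2+CE^2)(2\delta\mu s_q^2+CE^2)\leq4\delta^2\mu^2s_p^2s_q^2+C\delta E^2.$$
For small $\delta$ this gives
\begin{equation}\label{lower}
E\leq C\delta\mu\,s_ps_q.
\end{equation}
In particular $s_p,s_q>0.$

\subsection{Bases with the same orientation}
We orient $M,$ and choose positively oriented orthonormal bases such that
$$a'(X_1)=s_p,\qquad a'(X_2)=0,\qquad b'(Y_1)=s_q,\qquad b'(Y_2)=0.$$
We take $\alpha=s_q/\sqrt S$ and $\beta=s_p/\sqrt S,$ so that the sum on the right of (\ref{master2}) vanishes. We have
$$X_1'^\perp=c_p'\xi_1,\qquad X_2'^\perp=\xi_2,\qquad Y_1'^\perp=c_q'\eta_1,\qquad Y_2'^\perp=\eta_2$$
for two orthonormal bases $(\xi_1,\xi_2)$ and $(\eta_1,\eta_2)$ of $v'^\perp.$

The frames $(X_1',X_2',\nu_p')$ and $(Y_1',Y_2',\nu_q')$ define the same orientation of $\HH^3,$ whereas $\langle\nu_p',v'\rangle$ and $\langle\nu_q',v'\rangle$ have opposite signs by (\ref{signs}). So $(\xi_1,\xi_2)$ and $(\eta_1,\eta_2)$ differ by a reflection, and $\langle\xi_1,\eta_1\rangle+\langle\xi_2,\eta_2\rangle=0.$ It follows that
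$$|T'|\leq1-c_p'c_q'\leq S.$$
In view of (\ref{first}) and $c_p,c_q>0,$ the same argument gives $|T|\leq\mu^2S+o(1).$ Since $\alpha^2s_p^4+\beta^2s_q^4=s_p^2s_q^2$ and $\alpha\beta S=s_ps_q,$ inequalities (\ref{master2}) and (\ref{lower}) yield
$$\frac{1-\lambda}{4}\,\mu\,s_p^2s_q^2\leq C\mu\,s_ps_qE+CE^2\leq C\delta\,\mu\,s_p^2s_q^2.$$
This is false for small $\delta.$ Proposition \ref{prop chords} is now proved for $\kappa\leq0.$

\section{The comparison of chords in $\Sp^{n+1}$}\label{sec sphere}
Here $M$ is compact, and we only use $H\geq0$ and $|\vec H'|\leq H.$ We work with the Euclidean distances $D=2\sin(d/2)$ and $D'=2\sin(d'/2)$ in $\R^{n+2}$ and $\R^{N+1}.$ Suppose that the infimum $\lambda$ of $D/D'$ over the chords is less than $1.$ The chords on which $D/D'$ is close to $\lambda$ stay away from the diagonal, by (\ref{diag}), and from the antipodal pairs. So $\lambda>0,$ and it is attained on a non-empty compact set $K$ of chords.

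\subsection{The extremal chords are regular}
Let $h(t)=2\arcsin(\lambda\sin(t/2))$ on $[0,\pi],$ extended by a constant for $t\geq\pi.$ Then $h(d')\leq d$ on all chords, with equality exactly on $K.$ On $[0,\pi],$ the derivative $\dot h$ decreases strictly from $\lambda$ to $0.$ Hence $h$ is non-decreasing and $\lambda$-Lipschitz, and $h(s+t)<h(s)+h(t)$ for $s,t>0.$

Suppose that a point of $M$ divides a chord of $K$ into two chords, on which $(d,d')$ takes the values $(d_1,d_1')$ and $(d_2,d_2').$ Then
$$d=h(d')\leq h(d_1'+d_2')\leq h(d_1')+h(d_2')\leq d_1+d_2=d.$$
Equality in the last inequality gives $d_1',d_2'>0,$ and the middle inequality is then strict, which is absurd. By Lemma \ref{lem transverse}, all the chords of $K$ are regular.

\subsection{The maximum principle}
Let $W$ be a compact neighborhood of $K$ in $M\times M,$ made of regular chords with $D<D'.$ The function $\lambda D'-D$ vanishes on $K$ and is negative on $W\setminus K.$ For $\lambda_1<\lambda$ close to $\lambda,$ the function $Z=\lambda_1D'-D$ thus attains its maximum over $W$ at an interior point $(p,q),$ and $Z(p,q)<0.$

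The position vector of $M$ in $\R^{n+2}$ satisfies $\Delta x=nH\nu-nx.$ For $X\in T_pM$ and $Y\in T_qM,$ the vector $Y-X$ has three orthogonal components: $\cos(d/2)(b(Y)-a(X))$ in the direction of $q-p,$ $-\sin(d/2)(a(X)+b(Y))$ in the direction of $p+q,$ and $Y^\perp-X^\perp.$ Therefore $\partial_{(X,Y)}D=\cos(d/2)(b(Y)-a(X))$ and, for orthonormal bases,
$$\sum_i\Hess D\,(X_i,Y_i)=\frac BD-nD-n\cos\frac d2\,\bigl(H(p)c_p+H(q)c_q\bigr),$$
where
$$B=\sum_i\Bigl(|X_i^\perp-Y_i^\perp|^2+\sin^2\frac d2\,\bigl(a(X_i)+b(Y_i)\bigr)^2\Bigr).$$
The same computation for $F,$ valid also if $d'=\pi,$ gives
$$\sum_i\Hess D'(X_i,Y_i)\geq\frac{B'}{D'}-nD'-n\cos\frac{d'}2\,\Bigl(H(p)\sqrt{1-s_p^2}+H(q)\sqrt{1-s_q^2}\Bigr),$$
with $B'$ defined like $B.$

Since $(p,q)$ is a critical point of $Z,$ we have $a=\mu a'$ and $b=\mu b'$ with
$$\mu=\lambda_1\frac{\cos(d'/2)}{\cos(d/2)}\in[0,\lambda_1].$$
In particular $c_p\geq\sqrt{1-s_p^2}$ and $c_q\geq\sqrt{1-s_q^2}.$ For adapted bases, (\ref{adapted}) and Lemma \ref{lem ineq} (i) give $B\leq\mu^2B'.$ As $D>\lambda_1D',$ this implies $B/D\leq\lambda_1B'/D'.$ We conclude that
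$$\sum_i\Hess Z\,(X_i,Y_i)\geq-nZ(p,q)>0,$$
which is impossible at a maximum. This completes the proof of Proposition \ref{prop chords}.

\section{Sharpness of the hypotheses}\label{sec sharp}
Embeddedness cannot be dropped, as the universal cover of a Delaunay surface shows. To see that the bounds on $H$ are optimal, we consider surfaces invariant under a one-parameter group of isometries, with fundamental forms
$$ds^2+G(s)dt^2,\qquad II=l(s)ds^2+2m(s)ds\,dt+r(s)dt^2.$$
The reflection $\sigma(s,t)=(s,-t)$ preserves the metric and $H,$ and changes $m$ into $-m.$ If $H\not\equiv0$ and some orbit is not a curvature line, then $\sigma^*II\neq\pm II.$ Whenever $\sigma$ is defined on the surface, its composition with the inclusion is thus a non-trivial isometric embedding with the same mean curvature.

\begin{enumerate}
\item In $\R^3,$ consider a helicoid, with principal curvatures $\pm k.$ Its parallel surface at a small distance $\rho$ is a properly embedded plane, with $H=\rho k^2/(1-\rho^2k^2)>0.$ The orbit corresponding to the axis is not a curvature line. So $\inf H>0$ cannot be replaced by $H>0$ in (H1).
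\item In $\HH^3,$ consider a helicoid with principal curvatures $\pm k,$ $0<k\leq1/2.$ Its parallel surfaces at any distance $\rho$ are properly embedded planes. Their principal curvatures $\tanh(\rho\pm\operatorname{artanh}k)$ tend uniformly to $1$ as $\rho\to\infty.$ So the constant $1$ in (H2) cannot be lowered.
\item In $\Sp^3,$ consider the Hopf torus over a simple closed curve of length $L$ which bisects the area of $\Sp^2,$ and which is $C^2$-close to a great circle without being one. By \cite{Pi}, it is the quotient of the flat $(s,t)$-plane by the lattice generated by $(0,2\pi)$ and $(L/2,\pi);$ moreover $m=\pm1,$ and $H$ is the geodesic curvature of the curve. The lattice is $\sigma$-invariant and $|H|$ is arbitrarily small. So the constant $0$ in (H3) cannot be lowered.
\end{enumerate}

\appendix
\section{Elementary inequalities and short arcs}
\begin{lem}\label{lem ineq}
Let $0\leq\mu<1.$
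\begin{enumerate}
\item[(i)] If $r,s\in[-1,1],$ then
$\bigl|\sqrt{1-\mu^2r^2}-\sqrt{1-\mu^2s^2}\bigr|\leq\mu^2\bigl|\sqrt{1-r^2}-\sqrt{1-s^2}\bigr|.$
\item[(ii)] If $u\geq0$ and $u^2+s^2\leq1,$ then $\sqrt{1-\mu^2s^2}-\mu u\geq(1-\mu)(1+\mu(1-u)).$
\item[(iii)] If $\mu,t>0,$ then $\mu/\sinh(\mu t)-1/\sinh t\leq(1-\mu)/2.$
\item[(iv)] If $\sum_ir_i^2\leq1,$ then $\sum_i\bigl(1-\sqrt{1-r_i^2}\bigr)\leq1-\sqrt{1-\sum_ir_i^2}.$
\end{enumerate}
\end{lem}
\begin{proof}
(i) Multiply both sides by $\sqrt{1-\mu^2r^2}+\sqrt{1-\mu^2s^2}.$ The left side becomes $\mu^2|r^2-s^2|,$ and the right side becomes at least this.

(ii) Let $c=\sqrt{1-\mu^2s^2}$ and $m=1-\mu+\mu u.$ Then
$$c^2-m^2\geq1-\mu^2+\mu^2u^2-m^2=2\mu(1-\mu)(1-u),$$
and $0<c+m\leq2.$ Hence $c-m\geq\mu(1-\mu)(1-u).$

(iii) The left side is $(g(\mu t)-g(t))/t$ with $g(t)=t/\sinh t.$ Comparing derivatives gives $0\leq t\cosh t-\sinh t\leq\frac12\sinh^2t,$ that is $|\dot g|\leq1/2.$

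(iv) The function $1-\sqrt{1-t}$ is convex and vanishes at $0,$ so it is superadditive.
\end{proof}

The last lemma is an infinitesimal form of Schur's comparison theorem.

\begin{lem}\label{lem curves}
Let $\gamma,\tilde\gamma$ be smooth unit speed curves in space forms of curvature $\kappa,$ with curvature functions $k,\tilde k\geq0.$ Suppose that $\dist(\tilde\gamma(0),\tilde\gamma(t))\leq\dist(\gamma(0),\gamma(t))$ for small $t>0.$ Then $\tilde k(0)\geq k(0).$ If moreover $\tilde k=k>0$ near $0$ and $\gamma$ lies in a totally geodesic surface, then the torsion of $\tilde\gamma$ vanishes at $0.$
\end{lem}
\begin{proof}
If $\kappa\neq0,$ we realize the space form as a quadric in a Euclidean or Minkowski space. The quantity $P(t)=\langle\gamma(t)-\gamma(0),\gamma(t)-\gamma(0)\rangle$ is an increasing function of $\dist(\gamma(0),\gamma(t)).$ We write it as the double integral of $\langle\dot\gamma(r),\dot\gamma(s)\rangle,$ and apply the polarization identity first to $\dot\gamma$ and then to $\ddot\gamma.$ Since $\langle\ddot\gamma,\ddot\gamma\rangle=k^2+\kappa,$ this gives
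\begin{multline*}
P(t)=t^2-\frac12\int_0^t\!\!\int_0^t(s-r)\Bigl(\int_r^s(k^2+\kappa)\Bigr)dr\,ds\\
+\frac{t^6}{360}\langle\gamma^{(3)}(0),\gamma^{(3)}(0)\rangle+o(t^6).
\end{multline*}
The coefficient of $t^4$ is $-(k(0)^2+\kappa)/12,$ which proves the first claim. If $k>0$ and $\vartheta$ denotes the torsion, the Frenet equations give
$$\langle\gamma^{(3)},\gamma^{(3)}\rangle=(k^2+\kappa)^2+\dot k^2+k^2\vartheta^2.$$
Under the additional hypotheses we thus have $\tilde P(t)-P(t)=k(0)^2\tilde\vartheta(0)^2t^6/360+o(t^6),$ and the second claim follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{An} B. Andrews, \emph{Noncollapsing in mean-convex mean curvature flow}, Geom. Topol. 16 (2012), 1413--1418.
\bibitem{Ba} P. Bayard, \emph{Spinorial representation of submanifolds in $SL_n(\C)/SU(n)$}, arXiv:1802.09836.
\bibitem{BHS} A. I. Bobenko, T. Hoffmann and A. O. Sageman-Furnas, \emph{Compact Bonnet pairs: isometric tori with the same curvatures}, arXiv:2110.06335.
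\bibitem{Bre} S. Brendle, \emph{Two-point functions and their applications in geometry}, Bull. Amer. Math. Soc. 51 (2014), 581--596.
\bibitem{Br} R. Bryant, \emph{Surfaces of mean curvature one in hyperbolic space}, Ast\'erisque 154--155 (1987), 321--347.
\bibitem{CMW} H. I. Choi, W. H. Meeks III and B. White, \emph{A rigidity theorem for properly embedded minimal surfaces in $\R^3$}, J. Differential Geom. 32 (1990), 65--76.
\bibitem{Fr} T. Friedrich, \emph{On the spinor representation of surfaces in Euclidean 3-space}, J. Geom. Phys. 28 (1998), 143--157.
\bibitem{Gu} F. Guimar\~aes, \emph{Congruence theorems for capillary hypersurfaces and a substatic Heintze--Karcher inequality}, arXiv:2609.23304.
\bibitem{HM} O. Hijazi and S. Montiel, \emph{A holographic principle for the existence of parallel spinor fields and an inequality of Shi-Tam type}, arXiv:1502.04859.
\bibitem{La} H. B. Lawson, \emph{Complete minimal surfaces in $S^3$}, Ann. of Math. 92 (1970), 335--374.
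\bibitem{LMW} C. Li, P. Miao and Z. Wang, \emph{Uniqueness of isometric immersions with the same mean curvature}, arXiv:1802.04244.
\bibitem{MT1} W. H. Meeks III and G. Tinaglia, \emph{The rigidity of embedded constant mean curvature surfaces}, J. Reine Angew. Math. 660 (2011), 181--190; arXiv:0801.3409.
\bibitem{Mo} B. Morel, \emph{Surfaces in $\Sp^3$ and $\HH^3$ via spinors}, S\'emin. Th\'eor. Spectr. G\'eom. 23 (2005), 131--144.
\bibitem{Pi} U. Pinkall, \emph{Hopf tori in $S^3$}, Invent. Math. 81 (1985), 379--386.
\bibitem{Ra} J. Ramanathan, \emph{Rigidity of minimal surfaces in $S^3$}, Manuscripta Math. 60 (1988), 417--422.
\bibitem{Ro} A. Ros, \emph{Compact hypersurfaces with constant scalar curvature and a congruence theorem}, J. Differential Geom. 27 (1988), 215--223.
\bibitem{ST} B. Smyth and G. Tinaglia, \emph{The number of constant mean curvature isometric immersions of a surface}, Comment. Math. Helv. 88 (2013), 163--183.
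\end{thebibliography}

\end{document}
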